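# Complete varieties on which every vector bundle is trivial

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 3$ we construct a complete variety on which every vector bundle is trivial. For $n\ge4$ it is a normal toric variety. Hence separated schemes need not have the resolution property, which answers a question of Totaro. The examples can be chosen with $\operatorname{Br}\neq\operatorname{Br}'$. We also give an explicit complete toric threefold with no nontrivial toric vector bundle of any rank.

## 1. Introduction

Let $k$ be an algebraically closed field of any characteristic. Varieties are integral and separated, and toric varieties are normal. A scheme has the *resolution property* if every coherent sheaf is a quotient of a vector bundle.

### Four questions and what was known

1. *Does every separated scheme of finite type have the resolution property?* (Totaro [To, Question 1].) It holds for quasi-projective schemes and for smooth varieties. It holds for surfaces, by Schröer–Vezzosi [SV] and Gross [Gr]. Mathur–Schröer [MS] proved it away from codimension three for reduced separated excellent schemes.

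2. *Does every complete variety of positive dimension carry a nontrivial vector bundle?* This holds in dimension at most two. Perling–Schröer [PS] proved it for toric threefolds and certain other schemes, and tentatively conjectured a stronger statement for all proper schemes.

3. *Does every complete toric variety of positive dimension carry a nontrivial toric vector bundle?* Payne [Pa] found threefolds with none of rank at most $3$. Cristancho [Cr] recently excluded, on certain $n$-folds, those of rank at most $n+1$ with trivial Chern class and affinely independent Chern roots.

4. *On a separated scheme, does every class in $\operatorname{Br}'=H^2_{\text{ét}}(-,\mathbb G_m)_{\rm tors}$ come from an Azumaya algebra?* (Grothendieck.) This holds in the presence of an ample line bundle (Gabber, see [dJ]), on normal surfaces [Sc], and, under mild hypotheses, away from codimension three [Ma]. The counterexample of Edidin–Hassett–Kresch–Vistoli [EHKV] is not separated.

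### New results

The answer to all four questions is no.

**Theorem A.** *Let $n\ge3$ and let $p$ be a prime. There is a complete $n$-dimensional variety $Z$ on which every vector bundle is trivial, and such that $H^2_{\text{ét}}(Z,\mathbb G_m)$ has an element of order $p$. For $n\ge4$ one can take $Z$ toric. For $n=3$ one can take $Z$ with toric normalization.*

**Corollary B.** *For such a variety $Z$:*

1. *the resolution property fails;*
2. *$K_0(\operatorname{Vect}Z)\to K_0(\operatorname{Perf}Z)$ is not surjective;*
3. *$\operatorname{Br}(Z)=0\ne\operatorname{Br}'(Z)$;*
4. *every principal bundle on $Z$ under a linear algebraic group is trivial.*

**Theorem C.** *There is a complete toric threefold $Y$, with $12$ rays and $8$ maximal cones, on which every toric vector bundle is of the form $V\otimes\mathcal O_Y$ for a representation $V$ of the torus.*

The bound $n\ge3$ is optimal by [Gr], and the bound $n\geq4$ for toric varieties is optimal by [PS]. Theorem C is optimal because complete toric surfaces are projective. We do not settle Questions 1 and 2 for normal threefolds, or Question 4 for smooth varieties.

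Everything rests on the following criterion. Write $\operatorname{ch}_2(E)\cdot W$ for the degree of $\operatorname{ch}_2(E)$ on a $2$-cycle $W$.

**Theorem D.** *Let $X$ be a complete toric variety of dimension $n\ge2$ with cocharacter lattice $N$. Suppose there are $v_i\in N$ and maximal cones $\sigma_i$, for $i\in\mathbb Z/3$, with*

$$v_i\in\operatorname{int}\sigma_i,\qquad -v_{i-1}-2v_i\in\sigma_i. \tag{$*$}$$

*Let $E$ be a vector bundle on $X$, not necessarily equivariant, with $\operatorname{ch}_2(E)\cdot S=0$ for every invariant surface $S$. Then $E$ is trivial.*

### Method

Dasgupta, Khan, Biswas, Dey and Poddar [DKBDP] study a toric principal bundle by normalizing all its local sections at one point of the open orbit. The bundle is then recorded by its limiting behaviour along one-parameter subgroups through that point. Global questions become questions about the relative position of these limits. This viewpoint goes back to Klyachko [Kl], and Kaveh–Manon [KM] express it in terms of buildings.

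We use a similar viewpoint for bundles with no torus action, taking the *generic* point of the torus as base point. We measure the relative position of the limits along $x,y\in N$ by an integer $B(x,y)\ge0$. It is a local second Chern class of the kind studied by Wahl [Wa].

When $\operatorname{ch}_2$ vanishes numerically, $B$ satisfies two inequalities modelled on the nonpositive curvature of buildings. Condition $(*)$ lets us chain them into a cycle, much as in the non-projectivity arguments of Hironaka and Oda. This forces $B$ to vanish, and proves Theorem D (Sections 2–4). Sections 5 and 6 construct varieties on which its Chern class hypothesis is automatic.

## 2. The defect

Let $X$ be a complete toric variety of dimension $n\ge2$, with torus $T$, fan $\Sigma$ and dual lattices $N,M$. Write $t\mapsto t^x$ for the one-parameter subgroup given by $x\in N$. Until the proof of Theorem D, $E$ is a vector bundle of rank $r$ on $X$ such that

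$$\det E\cong\mathcal O_X,\qquad \operatorname{ch}_2(E)\cdot S=0\ \text{ for all invariant surfaces } S. \tag{H}$$

Let $R$ be a two-dimensional regular local ring with punctured spectrum $U$. Let $S\to\operatorname{Spec}R$ be a composition of blow-ups at closed points that are rational over the residue field. Let $G$ be a vector bundle on $S$. The $R$-module $F=H^0(U,G)$ is finite and reflexive, hence free. Define the *defect*

$$\delta(G)=\operatorname{length}\big(F/H^0(S,G)\big)+\operatorname{length}H^1(S,G)\in\mathbb Z_{\ge0}.$$

**Lemma 2.1.**

(a) *The defect is unchanged by further such blow-ups. It is also unchanged by a flat local extension $R\to R'$ of two-dimensional regular local rings with $\mathfrak m_RR'=\mathfrak m_{R'}$.*

(b) *Suppose $S$ dominates the blow-up $S_1$ of the closed point. For a closed point $y\in S_1$, let $\delta_y$ be the defect of $G$ over $\mathcal O_{S_1,y}$. Then $\delta(G)\ge\sum_y\delta_y$.*

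(c) *If $\delta(G)=0$ and $\det G$ is trivial, every frame of $G$ over $U$ extends to a frame over $S$. In particular $G$ is trivial.*

*Proof.* (a) A blow-up $\rho$ as above satisfies $R\rho_*\mathcal O=\mathcal O$, which gives the first claim. The second is flat base change.

(b) Let $\rho:S\to S_1$ be the given map. Put $G_1=(\rho_*G)^{\vee\vee}$ and $Q=G_1/\rho_*G$. Then $\sum\delta_y=\operatorname{length}Q+\operatorname{length}R^1\rho_*G$. Since $H^0(S_1,G_1)\subset F$, the cohomology sequence gives

$$\operatorname{length}Q\le\operatorname{length}\big(F/H^0(S,G)\big)+\operatorname{length}H^1(S_1,\rho_*G).$$

The Leray spectral sequence gives

$$\operatorname{length}H^1(S,G)=\operatorname{length}H^1(S_1,\rho_*G)+\operatorname{length}R^1\rho_*G.$$

Together these prove (b).

(c) The sections in the frame extend because $H^0(S,G)=F$. Their determinant is an element of $H^0(S,\mathcal O_S)=R$ that is invertible on $U$, hence a unit. ∎

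Suppose a rational map from a regular surface to $X$ is resolved over a closed point $y$ by such blow-ups. Its *defect at $y$* is the defect of the pullback of $E$.

**Lemma 2.2.** *Let $L/k$ be a field extension and $V$ a proper $L$-scheme of dimension two, possibly reducible or nonreduced. Let $y_1,\dots,y_m$ be rational points at which $V$ is a smooth surface. Let $\varphi:V\setminus\{y_1,\dots,y_m\}\to X$ be a $k$-morphism that is resolved by blowing up rational points. Let $F$ be the vector bundle on $V$ extending $\varphi^*E$. Then*

$$\chi(V,F)-r\chi(V,\mathcal O_V)=\sum_i\delta_{y_i}.$$

*Proof.* Let $V'\to V$ be the resolution and $\varphi':V'\to X_L$ the induced morphism. Riemann–Roch for singular schemes [Fu, §18.3] gives

$$\chi(V',\varphi'^*E)=\deg\big(\operatorname{ch}(E)\cap\varphi'_*\operatorname{Td}(V')\big).$$

The group $A_2(X_L)$ is generated by invariant surfaces. By (H), the right side therefore equals $r\chi(\mathcal O_{V'})=r\chi(\mathcal O_V)$. By Leray, the left side equals $\chi(V,F)-\sum\delta_{y_i}$. ∎

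## 3. Two inequalities

Let $K=k(T)$ and let $g\in T(K)$ be the generic point. For $x,y\in N$ consider

$$\varphi_{x,y}:\mathbb A^2_K\dashrightarrow X,\qquad (s,t)\mapsto g\,s^xt^y.$$

It is a morphism away from the origin, and it is resolved by blowing up torus-fixed points. Let $B(x,y)$ be its defect at the origin. Clearly $B(x,y)=B(y,x)\ge0$. The local ring $K[s,t]_{(s,t)}$ used here is also the local ring of $T\times\mathbb A^2$ at the generic point of $T\times\{0\}$.

**Proposition 3.1.** *For $x,y,a,b\in N$,*

$$B(x,y)\ge B(x,x+y)+B(x+y,y), \tag{I}$$

$$B(a+b,x)\ge B(a,x)+B(b,x)\quad\text{if $a,b$ lie in a common cone of }\Sigma. \tag{II}$$

*Proof.* On the two standard charts of the blow-up of the origin, $\varphi_{x,y}$ becomes $\varphi_{x,x+y}$ and $\varphi_{x+y,y}$. So (I) follows from Lemma 2.1(b).

To prove (II) we let two points of indeterminacy collide. Let $O=K[c]_{(c)}$, and let $u,t$ be coordinates on $\mathbb A^2_O\subset\mathbb P^2_O$. Consider the rational map

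$$\psi(u,t)=g\,u^a(u+c)^b\,t^x .$$

On $\mathbb A^2_O$ it is regular where $t\ne0$, because $a,b$ lie in a common cone. It is regular where $u(u+c)\ne0$, because $X$ is complete. So it is regular outside

$$C=\{t=0,\ u(u+c)=0\}.$$

The scheme $C$ is finite over $O$, hence closed in $\mathbb P^2_O$.

Take the closure of the graph of $\psi$ in $(\mathbb P^2_O\setminus C)\times X$, and glue it to $\mathbb A^2_O$ along $\mathbb A^2_O\setminus C$. The result is an integral scheme $\mathcal V$, proper and birational over $\mathbb P^2_O$. It is therefore proper and flat over $O$, with two-dimensional fibres. The map $\psi$ is a morphism on $\mathcal V\setminus C$.

Let $j:\mathcal V\setminus C\to\mathcal V$ be the inclusion, and put $\mathcal F=j_*\psi^*E$. This sheaf is coherent, since $C$ has codimension two in the regular open set $\mathbb A^2_O$. It is torsion free, hence flat over $O$. So the number

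$$e=\chi(\mathcal F|_V)-r\chi(\mathcal O_V)$$

is the same for the two fibres $V$ of $\mathcal V\to\operatorname{Spec}O$.

*Generic fibre.* Here $C$ consists of two rational points, and $\mathcal F$ restricts to the locally free extension of $\psi^*E$. Put $v=u+c$. The local ring at the point $u=t=0$ is the local ring of $T\times\mathbb G_m\times\mathbb A^2$, with coordinates $(g,v,u,t)$, at the generic point of $\{u=t=0\}$. There $\psi$ is the composite of $\varphi_{a,x}$ with the smooth morphism

$$T\times\mathbb G_m\times\mathbb A^2\to T\times\mathbb A^2,\qquad (g,v,u,t)\mapsto(gv^b,u,t).$$

By Lemma 2.1(a) the defect at this point is $B(a,x)$. In the same way the defect at the other point is $B(b,x)$. Lemma 2.2 gives $e=B(a,x)+B(b,x)$.

*Special fibre $V_0$.* Here $\psi$ is a morphism away from the origin of $\mathbb A^2_K\subset V_0$, and it equals $\varphi_{a+b,x}$ on $\mathbb A^2_K$. Let $F_0$ be the locally free extension of the pullback of $E$. Left exactness of $j_*$ gives an injection $\mathcal F/c\mathcal F\hookrightarrow F_0$, whose cokernel is supported at the origin. By Lemma 2.2,

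$$e\le\chi(F_0)-r\chi(\mathcal O_{V_0})=B(a+b,x).\qquad∎$$

## 4. Proof of Theorem D

**Lemma 4.1.** *Let $F$ be a reflexive sheaf on $P=(\mathbb P^1)^n$, with $n\ge2$. Let $S_{ij}$ be the generic fibre of the projection forgetting the $i$th and $j$th coordinates. If $F$ is trivial on every $S_{ij}$, then $F$ is trivial.*

*Proof.* We use induction on $n$; the case $n=2$ is the hypothesis. Let $\pi:P\to P'$ forget the first coordinate. Since $\pi$ is flat and proper, $F'=\pi_*F$ and $\pi^*F'$ are reflexive. By flat base change, the natural map $\pi^*F'\to F$ is an isomorphism on each $S_{1j}$.

A prime divisor of $P$ has positive degree in some variable, so its generic point lies on some $S_{1j}$. Thus $\pi^*F'\to F$ is an isomorphism in codimension one, hence everywhere.

The sheaf $F'$ becomes trivial on each generic coordinate surface of $P'$ after a field extension. Triviality on such a surface means that the evaluation map $H^0\otimes\mathcal O\to F'$ is an isomorphism, so it descends. By induction $F'$ is trivial. ∎

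**Lemma 4.2.** *Assume (H). Suppose $N$ has a basis $b_1,\dots,b_n$ with $B(\pm b_i,x)=0$ for all $i$ and all $x\in N$. Then $E$ is trivial.*

*Proof. Step 1: generic curves.* One blow-up resolves $\varphi_{b_i,-b_i}$, and the exceptional curve maps to $X$ by $z\mapsto gz^{b_i}$. By Lemma 2.1(c), the pullback of $E$ to this copy of $\mathbb P^1_K$ is trivial.

*Step 2: generic surfaces.* View $\varphi_{b_i,b_j}$ as a rational map on $\mathbb P^1_K\times\mathbb P^1_K$. Let $G$ be the vector bundle extending the pullback of $E$; its determinant is trivial. The defects at the four corners are $B(\pm b_i,\pm b_j)=0$. So $\chi(G)=r$ by Lemma 2.2. By Step 1, $G$ is trivial on the curves $\{t=1\}$ and $\{s=1\}$.

Let $q$ be the projection to the $t$-line. Then $q_*G$ is a vector bundle of rank $r$, the sheaf $R^1q_*G$ has finite length, and $q^*q_*G\to G$ is injective. Taking determinants gives $\deg q_*G\le0$. On the other hand,

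$$r=\chi(G)=r+\deg q_*G-\operatorname{length}R^1q_*G .$$

So the degree is zero and $G=q^*q_*G$. Restricting to $\{s=1\}$ shows that $G$ is trivial.

*Step 3: a frame on the torus.* Compactify $T$ to $P=(\mathbb P^1)^n$ using the basis $b_i$. The birational map $P\dashrightarrow X$ is defined in codimension one. Let $F$ be the reflexive sheaf on $P$ extending the pullback of $E$. After extending scalars to $K$ and translating by $g$, the restriction $F|_{S_{ij}}$ is the bundle of Step 2. By Lemma 4.1, $F$ is trivial. A frame of $F$ restricts to a frame $\mathbf e$ of $E|_T$.

*Step 4: the frame extends.* For $x\in N$, let $\varphi_x:T\times\mathbb A^1\to X$ be the morphism $(g,s)\mapsto gs^x$. Call $x$ *good* if $\varphi_x^*\mathbf e$ is a frame of $\varphi_x^*E$ at the generic point of $T\times\{0\}$. The vectors $0$ and $\pm b_i$ are good by construction.

Suppose $x,y$ are good and $B(x,y)=0$. Then $\varphi_{x,y}^*\mathbf e$ is a frame on the punctured spectrum at the origin. By Lemma 2.1(c) it is a frame at the generic point of the first exceptional curve. On a chart of the blow-up, the map to $X$ is $(g,s,t)\mapsto\varphi_{x+y}(gt^y,s)$. Hence $x+y$ is good.

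It follows that every $x\in N$ is good. Taking $x$ to be the generator of a ray of $\Sigma$, we see that $\mathbf e$ is a frame at the generic point of each boundary divisor. Since $X$ is normal, $\mathbf e$ is a frame on $X$. ∎

*Proof of Theorem D.* A direct summand of a trivial bundle on $X$ is the image of a constant idempotent matrix, so it is trivial. We may therefore replace $E$ by $E\oplus E^\vee$ and assume (H).

Fix $m\ge1$ and put $w_i=mv_i$. By $(*)$, each of the decompositions

$$-w_i-w_{i+1}=w_{i+1}+(-w_i-2w_{i+1}),\qquad -w_i=w_{i+1}+(-w_i-w_{i+1}) \tag{1}$$

has both summands in $\sigma_{i+1}$. In particular $-v_i\in\operatorname{int}\sigma_{i+1}$.

Put $\beta_i=B(w_i,-w_i-w_{i+1})$. By (I),

$$\beta_i\ge B(w_i,-w_{i+1})+B(-w_{i+1},-w_i-w_{i+1}).$$

Apply (II) to both arguments of the last term, using (1):

$$B(-w_{i+1},-w_i-w_{i+1})\ge B(-w_{i+1}-w_{i+2},\,w_{i+1})=\beta_{i+1}.$$

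Thus $\beta_i\ge B(w_i,-w_{i+1})+\beta_{i+1}$. Summing over $i\in\mathbb Z/3$ gives

$$B(mv_i,-mv_{i+1})=0\qquad\text{for all } i \text{ and all } m\geq 1.$$

Let $x\in\sigma_1\cap N$ and $y\in\sigma_3\cap N$. For large $m$ we have $mv_1-x\in\sigma_1$ and $-mv_2-y\in\sigma_3$. So (II) gives $B(x,y)\le B(mv_1,-mv_2)=0$.

The open cone $\Omega=\operatorname{int}\sigma_3\cap(-\operatorname{int}\sigma_1)$ contains $v_3$. Being nonempty, it contains a basis of $N$. Let $b\in\Omega\cap N$ and $x\in N$. For large $m$ we have $x-mb\in\sigma_1$, so repeated use of (I) gives

$$B(b,x)\le B(b,x-mb)=0.$$

Symmetrically, $B(-b,x)=0$. Lemma 4.2 now applies. ∎

## 5. Toric examples in dimension at least four

All cones are rational. We call two cones *disjoint* if they meet only at $0$, and otherwise say that they *meet*.

**Proposition 5.1.** *Let $n\ge4$, and let $\tau_1,\dots,\tau_s\subset N_{\mathbb R}\cong\mathbb R^n$ be pairwise disjoint, nonzero, strongly convex polyhedral cones. There is a complete fan $\Sigma$ such that each $\tau_i\setminus0$ lies in the interior of a maximal cone and $A_2(X(\Sigma))\otimes\mathbb Q=0$. The vanishing persists if $N$ is replaced by a sublattice of finite index.*

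Apply this to the cones $\tau_i=\operatorname{cone}(e_i,-e_{i-1}-2e_i)\subset\mathbb R^3\subset\mathbb R^n$, for $i\in\mathbb Z/3$. They are disjoint: the spans of $\tau_i$ and $\tau_{i+1}$ intersect in $\mathbb Re_i$, and the two cones contain opposite halves of that line. The resulting fan satisfies $(*)$, and every surface is torsion in the Chow group. By Theorem D, **every vector bundle on $X(\Sigma)$ is trivial.**

The rest of this section proves Proposition 5.1.

### 5.1 Cutting caps out of an arrangement

Let $\mathcal H\subset M_{\mathbb Q}$ be a finite set of at least $n$ linear forms in general position, meaning that any $n$ of them are independent. Let $\Gamma$ be the complete fan cut out by their kernels. A nonzero cone of $\Gamma$ of codimension $d$ lies on exactly $d$ of these hyperplanes.

A *cap* is a cone $\kappa=\{G\le0\}$, where

$$G=\sum_{h\in\mathcal H}g_h|h|-\ell,\qquad g_h\in\mathbb Q_{>0},\quad \ell\in M_{\mathbb Q},$$

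and $G$ is nonzero on every ray of $\Gamma$ and negative on some ray. It is $n$-dimensional. It is strongly convex because $G(x)+G(-x)>0$ for $x\neq0$.

For a chamber $\gamma$ of $\Gamma$, let $G_\gamma$ be the linear form equal to $G$ on $\gamma$. Then $G\ge G_\gamma$, with equality exactly on $\gamma$. So $\kappa=\bigcap_\gamma\{G_\gamma\le0\}$, and its proper faces are the cones $\gamma\cap\{G=0\}$ for $\gamma\in\Gamma$.

Let $\kappa_j=\{G_j\le0\}$ be finitely many pairwise disjoint caps, with coefficients $g_{j,h}$. For $\gamma\in\Gamma$ put

$$\gamma^\circ=\gamma\cap\{G_j\ge0\text{ for all }j\},\qquad \gamma^j=\gamma\cap\{G_j=0\}.$$

The faces of $\gamma^\circ$ are the cones $\delta^\circ$ and $\delta^j$, for $\delta$ a face of $\gamma$. Moreover $\gamma^\circ\cap\delta^\circ=(\gamma\cap\delta)^\circ$ and $\gamma^\circ\cap\kappa_j=\gamma^j$. Hence the cones $\kappa_j$, $\gamma^\circ$, $\gamma^j$ form a complete fan $\Sigma$.

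For $\gamma\neq0$ we record two facts.

- The cone $\gamma^j$ is nonzero exactly when $G_j$ takes both signs on $\gamma$. It then has dimension $\dim\gamma-1$ and contains relative interior points of $\gamma$.
- If $\gamma$ lies in a cap, then $\gamma^\circ=0$. Otherwise the connected set $\gamma\setminus0$ is not covered by the caps, so $\dim\gamma^\circ=\dim\gamma$.

### 5.2 Relations among surfaces

By [FS], the group $A_2(X(\Sigma))$ is generated by the orbit closures $V(\tau)$ with $\tau$ of codimension two. For each cone $\rho$ of codimension three, a homomorphism $w:A_2\to\mathbb Q$ satisfies

$$\sum_{\tau\supset\rho}w(V(\tau))\,n_{\tau,\rho}=0,$$

where $n_{\tau,\rho}$ is the primitive generator of the image of $\tau$ in $N_{\mathbb R}/\operatorname{span}\rho$.

We rewrite this in a form that does not depend on the lattice. For a rational basis $u,u'$ of $\tau^\perp$, let $|u\wedge u'|$ be its area relative to $M\cap\tau^\perp$, and put

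$$w(\tau;u,u')=w(V(\tau))/|u\wedge u'|.$$

A basis of $\rho^\perp$ gives coordinates on $N_{\mathbb R}/\operatorname{span}\rho$. In these coordinates the cross product $u\times u'$ equals $\pm|u\wedge u'|\,n_{\tau,\rho}$, up to a factor independent of $\tau$. Choosing signs so that it points into $\tau$, we get

$$\sum_{\tau\supset\rho}w(\tau;u,u')\;u\times u'=0. \tag{2}$$

Write $L_{hh'}=\{h=h'=0\}$. The fan $\Sigma$ has two kinds of cones of codimension two.

- For $\tau^\circ\neq0$, with $\tau\subset L_{hh'}$ of codimension two in $\Gamma$, put $c(\tau)=w(\tau^\circ;h,h')$.
- For $\omega^j\neq0$, with $\omega\subset\{h=0\}$ of codimension one in $\Gamma$, put $f_j(\omega)=w(\omega^j;h,u)$. Here $u$ is any linear form equal to $G_j$ on $\omega$.

Since $n\ge4$, cones of codimension three are nonzero. They too are of two kinds.

*At $\rho^\circ$, with $\rho\in\Gamma$ of codimension three.* Use as coordinates the three forms of $\mathcal H$ vanishing on $\rho$. The six vectors in (2) are the positive and negative coordinate vectors. So $c$ takes the same value on two cones of $L_{hh'}$ that are adjacent across $\rho$.

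*At $\tau^j$, with $\tau\subset L_{hh'}$ of codimension two.* Near the relative interior of $\tau$, write $G_j=g_{j,h}|h|+g_{j,h'}|h'|+m$ with $m$ linear. Let $\omega_\pm\subset\{h=0\}$ and $\omega'_\pm\subset\{h'=0\}$ be the four walls of $\Gamma$ containing $\tau$. In the coordinates $(h,h',m)$, the vectors in (2) for $\tau^\circ$, $\omega_\pm^j$ and $(\omega'_\pm)^j$ are

$$(0,0,1),\qquad(0,\pm1,-g_{j,h'}),\qquad(\pm1,0,-g_{j,h}).$$

Thus $f_j(\omega_+)=f_j(\omega_-)$, $f_j(\omega'_+)=f_j(\omega'_-)$, and

$$c(\tau)=2g_{j,h'}f_j(\omega_+)+2g_{j,h}f_j(\omega'_+).$$

The facets of the cone $\kappa_j\cap\{h=0\}$ are connected through its faces of codimension two. So $f_j(\omega)$ depends only on $j$ and $h$; call it $f_{j,h}$.

For $\tau\subset L_{hh'}$ contained in $\kappa_j$, define $c(\tau)=2g_{j,h'}f_{j,h}+2g_{j,h}f_{j,h'}$. This formula then holds for every $\tau$ meeting $\kappa_j$. Now $c$ agrees on any two adjacent cones of $L_{hh'}$. Indeed, either their common facet lies in a cap and the formula applies to both, or the first kind of relation applies. So $c$ has a constant value $c_{hh'}$ on $L_{hh'}$, and

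$$\frac{c_{hh'}}{g_{j,h}\,g_{j,h'}}=\frac{2f_{j,h}}{g_{j,h}}+\frac{2f_{j,h'}}{g_{j,h'}}\qquad\text{whenever $L_{hh'}$ meets $\kappa_j$.} \tag{3}$$

If $\{h=0\}$ meets $\kappa_j$, it contains a ray of $\Gamma$ lying in $\kappa_j$. This ray lies on at least three hyperplanes $h,h',h''$. If all the $c_{hh'}$ vanish, the three corresponding equations (3) give $f_{j,h}=0$, and so $w=0$.

It remains to choose the caps so that (3) forces every $c_{hh'}$ to vanish.

### 5.3 Choosing the caps

Thicken the $\tau_i$ to pairwise disjoint strongly convex cones

$$C_i=\{h\ge0\text{ for all } h\in\mathcal H_i\},\qquad \tau_i\setminus0\subset\operatorname{int}C_i.$$

These conditions are open in the forms $h$, so we may assume that $\bigcup\mathcal H_i$ is in general position. Given $\eta>0$, enlarge this set to a set $\mathcal H$ in general position whose chambers have diameter less than $\eta$ on the unit sphere.

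A *site* for a pair $\{h,h'\}\subset\mathcal H$ is a two-dimensional cone $\varepsilon\in\Gamma$, disjoint from all the $C_i$, such that one of $h,h'$ vanishes on $\varepsilon$ and the other vanishes on exactly one ray of $\varepsilon$.

**Claim.** *If $\eta$ is small, one can choose a site for every pair so that the chosen sites are pairwise disjoint.*

The unit sphere of a codimension-two subspace is connected and contains antipodal points. So it is not covered by the $C_i$. By compactness of the Grassmannian, there is $\eta_0>0$ such that every such sphere has a point at distance at least $\eta_0$ from $\bigcup C_i$.

Thus $L_{hh'}$ contains an arc of length $\eta_0/2$ at distance at least $\eta_0/2$ from $\bigcup C_i$. Every point of the arc is within $\eta$ of a ray of $\Gamma$ in $L_{hh'}$. If $\eta<\eta_0/4$, each of these rays bounds a site, and distinct rays give distinct sites. So for small $\eta$ every pair has at least $16n^2$ sites.

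Form a graph whose vertices are the couples (pair, site for that pair). Join two vertices if their sites share a ray. A ray lies on $2(n-1)$ two-dimensional cones, and each of these is a site for at most $2(n-2)$ pairs. So all degrees are less than $8n^2$.

Haxell's theorem [Hax] states that if the vertices of a graph of maximum degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class. This proves the claim.

We now put a cap around each $C_i$ and around each chosen site. In each case let $\ell$ be a rational linear form that is positive on the nonzero points of that cone.

For $C_i$, fix $\epsilon>0$ with $\epsilon\sum_{\mathcal H}|u|<\ell$ on $C_i\setminus0$, and take

$$G=R\sum_{u\in\mathcal H_i}(|u|-u)+\epsilon\sum_{u\in\mathcal H}|u|-\ell .$$

For the site $\varepsilon$ chosen for $\{h,h'\}$, let $s_u\in\{0,\pm1\}$ be the sign of $u$ on the relative interior of $\varepsilon$, and take

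$$G=R\sum_{u\in\mathcal H}a_u(|u|-s_uu)-\ell,\qquad a_h=a_{h'}=1,\quad a_u=3\text{ otherwise}.$$

In both cases $G$ is negative on the nonzero points of the given cone. The coefficient of $R$ is nonnegative and vanishes exactly on that cone. So for large $R$ these functions define pairwise disjoint caps.

Consider the site $\varepsilon$ for $\{h,h'\}$, say with $h|_\varepsilon=0$. Since $n-2\ge2$, another form $a\in\mathcal H$ vanishes on $\varepsilon$. One ray of $\varepsilon$ is cut out by $h'$, and the other by a fourth form $b$. The cap around $\varepsilon$ therefore meets $L_{hh'}$, $L_{ah'}$, $L_{hb}$ and $L_{ab}$. Eliminating the $f$'s from the four equations (3) gives

$$c_{hh'}=\tfrac13c_{hb}+\tfrac13c_{ah'}-\tfrac19c_{ab}.$$

There is such an equation for every pair, so $\max|c|\le\frac79\max|c|$. Hence all $c_{hh'}$ vanish. This proves Proposition 5.1. ∎

## 6. Threefolds

### 6.1 Two twisted prisms

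Twisted prisms are a classical source of non-projective fans; compare [Ei]. Given vectors $p_j,q_j\in\mathbb Z^3$ for $j\in\mathbb Z/m$, put

$$\ell_j=\det(p_j,p_{j+1},\cdot),\qquad \ell'_j=\det(q_{j+1},q_j,\cdot).$$

Assume the following for every $j$:

- $\ell_j$ is positive on the $p$'s other than $p_j,p_{j+1}$, and negative on $q_j,q_{j+1}$;
- $\ell'_j$ is positive on the $q$'s other than $q_j,q_{j+1}$, and negative on $p_j,p_{j+1}$.

Then the cones

$$\kappa_+=\operatorname{cone}(p_0,\dots,p_{m-1}),\qquad \kappa_-=\operatorname{cone}(q_{m-1},\dots,q_0),\qquad \kappa_j=\operatorname{cone}(p_{j+1},p_j,q_j,q_{j+1})$$

are the maximal cones of a complete fan.

Indeed, the inequalities say that each is a strongly convex polygonal cone, positively oriented in the listed cyclic order. So they define a map from the boundary of a prism to $S^2$ that is a local homeomorphism away from the vertices. At a vertex, three angles less than $\pi$ add up to a positive multiple of $2\pi$, hence to $2\pi$. The map is therefore a covering, and so a homeomorphism.

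Let $\theta(x,y,z)=(z,x,y)$. We use two examples.

- **$Y_3$:** $m=3$, $p_0=(3,0,1)$, $q_0=(0,-1,-2)$, and $\theta$ raises indices by $1$.
- **$Y_6$:** $m=6$, $p_0=(3,0,1)$, $p_1=(1,2,0)$, $q_0=(-1,-1,-3)$, $q_1=(-2,0,-1)$, and $\theta$ raises indices by $2$.

By symmetry, the following table verifies all the inequalities. The third column lists the values on the remaining $p$'s (for $\ell_j$) or $q$'s (for $\ell'_j$). The fourth lists the values on $q_j,q_{j+1}$ (for $\ell_j$) or $p_j,p_{j+1}$ (for $\ell'_j$).

| Fan | Form | Positive values | Negative values |
|---|---|---|---|
| $Y_3$ | $\ell_0=(-3,1,9)$ | $28$ | $-19,\ -3$ |
| $Y_3$ | $\ell'_0=(-1,-4,2)$ | $9$ | $-1,\ -13$ |
| $Y_6$ | $\ell_0=(-2,1,6)$ | $1,13,19,2$ | $-17,\ -2$ |
| $Y_6$ | $\ell_1=(0,0,1)$ | $2,3,1,1$ | $-1,\ -1$ |
| $Y_6$ | $\ell'_0=(-1,-5,2)$ | $6,11,14,1$ | $-1,\ -11$ |
| $Y_6$ | $\ell'_1=(1,-1,-2)$ | $1,4,5,6$ | $-1,\ -2$ |

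In both fans $q_1=-e_3-2e_1$, and $e_1=p_0+q_1$ lies on a diagonal of $\kappa_0$, hence in its interior. So both satisfy $(*)$, with $v_i=e_i$ and $\sigma_i=\theta^{i-1}\kappa_0$.

### 6.2 Proof of Theorem C

**Lemma 6.1.** *A continuous function $f$ on $\mathbb R^3$ that is a quadratic form on each maximal cone of $Y_6$ is a global quadratic form.*

*Proof.* Subtracting a quadratic form, we may assume $f=0$ on $\kappa_+$. Let $f_j$ and $f_-$ be the forms on $\kappa_j$ and $\kappa_-$. Then $f_j=0$ on $\ker\ell_j$, and $f_j=f_-$ on $\ker\ell'_j$. So $f_-$ vanishes on the six lines $\ker\ell_j\cap\ker\ell'_j$. These are spanned by the $\theta$-orbits of $(1,1,0)$ and $(32,-2,11)$.

Use the coordinates $(x+y-z,\,-x+y+z,\,x-y+z)$. The first orbit gives the coordinate axes, and the second gives the cyclic permutations of $(19,-23,45)$. A nonzero quadratic form vanishes on all six lines only if the circulant matrix with entries $\frac1{19},-\frac1{23},\frac1{45}$ is singular. It is not, because these real numbers have nonzero sum and are not all equal. Hence $f_-=0$.

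It follows that $f_j=t_j\ell_j\ell'_j$ for scalars $t_j$. Continuity at $p_1+q_1$ and at $p_2+q_2$ gives $22t_0=t_1$ and $2t_1=17t_2$. By symmetry $t_0=(44/17)^3t_0$. So all $t_j$ vanish. ∎

Let $E$ be a toric vector bundle on $Y=Y_6$. For a maximal cone $\sigma$, let $u_{\sigma,1},\dots,u_{\sigma,r}$ be the weights of $E$ at the corresponding fixed point. The forms $\frac12\sum_iu_{\sigma,i}^2$ agree on common faces [Kl, Pa]. By Lemma 6.1 they all equal one form $f$.

Let $S$ be an invariant surface and $\tilde S$ a toric resolution of it. The localization formula [EG] gives

$$\operatorname{ch}_2(E)\cdot S=\sum_{y\in\tilde S^T}\frac{f}{e^T(T_y\tilde S)}=f\int_{\tilde S}1=0.$$

By Theorem D, $E$ is trivial. So the equivariant evaluation map $H^0(Y,E)\otimes\mathcal O_Y\to E$ is an isomorphism. ∎

### 6.3 A threefold with only trivial bundles

Let $Y=Y_3$, formed with respect to any sublattice of finite index in $\mathbb Z^3$. We pinch $Y$ along a surface so as to force the Chern class hypothesis of Theorem D. Let $y_j$ be the fixed point of $\kappa_j$, and let $x$ be the fixed point of $\kappa_+$.

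**Step 1: projective models.** Subdivide each $\kappa_j$ along $\operatorname{cone}(p_{j+1},q_j)$. This gives a simplicial toric variety $Y^+$ and a morphism $\mu:Y^+\to Y$. It contracts one curve to each $y_j$ and is an isomorphism elsewhere. Up to $\theta$, the wall relations of $Y^+$ are

$$\begin{aligned}13p_0+19q_1&=p_1+3q_0, &\qquad 28q_0+19p_2&=p_0-3p_1,\\ 9p_1+13q_2&=2q_1-q_0, & 19q_0+13p_2&=-2p_1-q_1.\end{aligned}$$

In each relation the vectors on the right span the wall. A piecewise linear function is strictly convex across that wall exactly when the left side exceeds the right side after each vector is replaced by its value.

Giving all six vectors the value $1$ shows that $Y^+$ is projective. Now give $p_0,q_1$ the value $1$ and the other four vectors the value $8$. This gives equality on the wall inside $\kappa_0$ and strict inequality on all other walls. So the fan in which only $\kappa_1,\kappa_2$ are subdivided is projective. By symmetry, the complement in $Y$ of any two of the points $y_j$ is quasi-projective.

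**Step 2: a surface in $Y$.** The group $\operatorname{Cl}(Y^+)_{\mathbb Q}=\operatorname{Pic}(Y^+)_{\mathbb Q}$ has dimension three. Choose effective very ample divisors $A_1,A_2,A_3$ whose classes span it. Choose them to avoid $x$ and to contain no contracted curve.

The section defining $A_1+A_2+A_3$, together with three general sections of the same line bundle, defines a finite surjective morphism $f:Y^+\to\mathbb P^3$. It satisfies $f^*\Pi=A_1+A_2+A_3$ for a plane $\Pi$. Let $Q\subset\mathbb P^3$ be a general quadric, and put

$$D^+=f^{-1}(\Pi\cup Q)_{\rm red},\qquad D=\mu(D^+)_{\rm red}\subset Y.$$

The surface $D^+$ is connected, since it supports an ample divisor. It avoids $x$ and contains no contracted curve. So $D^+\to D$ is finite, and it is an isomorphism away from the $y_j$.

The line bundles $\mathcal O_\Pi(2)$ and $\mathcal O_Q(1,3)$ both have degree $4$ on the smooth conic $\Pi\cap Q$. They glue to an ample line bundle on $\Pi\cup Q$. Its pullback to $D^+$ is trivial over a neighbourhood of each $y_j$, because $D^+\to D$ is finite. It therefore descends to a line bundle $H$ on $D$, which is ample. By the projection formula,

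$$H^2\cdot\mu_*f^*\Pi=4\deg f,\qquad H^2\cdot\mu_*f^*Q=6\deg f. \tag{4}$$

**Step 3: pinching.** Three general sections of a very ample power $H^m$ define a finite surjective morphism $h:D\to\mathbb P^2$ that separates the points $y_j$. By Step 1, every fibre of $h$ lies in an affine open subset of $Y$.

Under this condition the pushout

$$Z=Y\sqcup_D\mathbb P^2$$

exists as a separated scheme of finite type, and $\mathcal O_Z=\mathcal O_Y\times_{\mathcal O_D}\mathcal O_{\mathbb P^2}$ ([Fe]; [St, Tags 0E25–0E27]). The map $\nu:Y\to Z$ is finite and surjective, and it is an isomorphism away from $D$. Since $\mathcal O_{\mathbb P^2}\to h_*\mathcal O_D$ is injective, so is $\mathcal O_Z\to\nu_*\mathcal O_Y$. Thus $Z$ is a complete variety with normalization $Y$.

**Step 4: every vector bundle $E$ on $Z$ is trivial.** Put $t=\operatorname{ch}_2(E)\cdot\mathbb P^2$. For a $2$-cycle $W$ on $D$ we have

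$$\operatorname{ch}_2(\nu^*E)\cdot W=t\,m^2\,(H^2\cdot W).$$

On $Y^+$, the divisor $f^*Q$ is linearly equivalent to $2f^*\Pi$. So (4) gives $6t=8t$, and $t=0$. Hence $\operatorname{ch}_2(\nu^*E)\cdot\mu_*A_i=0$ for each $i$. These classes span $A_2(Y)_{\mathbb Q}$, so $\nu^*E$ is trivial by Theorem D.

It follows that $h^*(E|_{\mathbb P^2})$ is trivial. Every line in $\mathbb P^2$ is dominated by a curve in $D$, so $E$ has trivial splitting type on every line. This makes $E|_{\mathbb P^2}$ trivial: on the blow-up of a point it is pulled back from the base of the ruling, and it is trivial on the exceptional section.

Finally, frames of $E$ on $Y$ and on $\mathbb P^2$ differ along $D$ by a constant matrix, because $D$ is proper, reduced and connected. After correcting one frame by this matrix, they glue to a frame on $Z$. ∎

## 7. Brauer classes, and the proofs of Theorem A and Corollary B

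*Proof of Theorem A.* For $n\ge4$, let $X=Z$ be the toric variety of Section 5, let $\nu$ be the identity, and let $\sigma$ be any maximal cone. For $n=3$, let $\nu:X=Y_3\to Z$ be as in Section 6.3, and let $\sigma=\kappa_+$. Let $x$ be the fixed point of $\sigma$.

Both constructions work for every sublattice of finite index, since the vectors in $(*)$ can be scaled. We choose one that produces a Brauer class.

Let $v\in N$ be primitive and interior to $\sigma$, and write $N=\mathbb Zv\oplus N_0$. Let $u_i\in M$ be the facet normals of $\sigma$. Choose $a$ so that $p^a$ divides none of the numbers $\langle u_i,v\rangle$. Replace $N$ by $N'=\mathbb Zv\oplus p^aN_0$, and let $m:N'\to\mathbb Z$ be the coefficient of $v$.

If $y\in N'$ and $\langle u_i,y\rangle=0$, then $p^a$ divides $m(y)\langle u_i,v\rangle$, so $p$ divides $m(y)$. Thus $m/p$ is integral on the span of every proper face of $\sigma$, but not on $N'$. It defines a line bundle $L$ of order exactly $p$ on $U_\sigma\setminus x$, where $U_\sigma$ is the affine chart of $\sigma$.

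Choose an open neighbourhood $U\subset U_\sigma$ of $x$, disjoint from $D$ if $n=3$. We regard it also as an open subset of $Z$. Mayer–Vietoris gives an exact sequence

$$\operatorname{Pic}U\oplus\operatorname{Pic}(Z\setminus x)\to\operatorname{Pic}(U\setminus x)\xrightarrow{\ \partial\ }H^2_{\text{ét}}(Z,\mathbb G_m).$$

Suppose $\partial L=0$. Then $L\cong L_1\otimes L_2$ on $U\setminus x$, with $L_1\in\operatorname{Pic}U$ and $L_2\in\operatorname{Pic}(Z\setminus x)$. The bundle $L_2^p$ glues with $L_1^{-p}$ to a line bundle on $Z$, so it is trivial.

The fan of $X\setminus x$ contains an $n$-dimensional cone, so $\operatorname{Pic}(X\setminus x)$ is torsion free [CLS, Proposition 4.2.5]. Hence $\nu^*L_2$ is trivial, and $L\cong L_1$ on $U\setminus x$. So $L$ extends to a line bundle on $U_\sigma$. But $\operatorname{Pic}U_\sigma=0$ and $L$ is nontrivial, a contradiction. Therefore $\partial L$ has order $p$. ∎

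*Proof of Corollary B.*

1. The ideal sheaf of a closed point has no nonzero global section. So it is not a quotient of a trivial bundle.

2. The structure sheaf of a smooth closed point is a perfect complex of rank $0$ and Euler characteristic $1$. Its class is not a multiple of $[\mathcal O_Z]$.

3. An Azumaya algebra $\mathcal A$ is trivial as a vector bundle, so $\mathcal A\cong H^0(Z,\mathcal A)\otimes\mathcal O_Z$ as algebras. Restricting to a closed point shows that $H^0(Z,\mathcal A)$ is a matrix algebra. Thus $\operatorname{Br}(Z)=0$, while $\operatorname{Br}'(Z)\neq0$ by Theorem A.

4. Embed the group $G$ in $\operatorname{GL}_r$. A principal $G$-bundle is a reduction of the trivial $\operatorname{GL}_r$-bundle, so it is given by a morphism $Z\to\operatorname{GL}_r/G$. The target is quasi-projective, $Z$ is complete, and $\operatorname{Pic}Z=0$. So the morphism is constant and the bundle is trivial. ∎

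## References

[CLS] D. Cox, J. Little, H. Schenck, *Toric Varieties*, Amer. Math. Soc., 2011.

[Cr] S. Cristancho, *Toric vector bundles with trivial Chern class and flag decorations*, arXiv:2609.17898.

[DKBDP] J. Dasgupta, B. Khan, I. Biswas, A. Dey, M. Poddar, *Classification, reduction and stability of toric principal bundles*, arXiv preprint, December 2020.

[dJ] A. J. de Jong, *A result of Gabber*, preprint.

[EG] D. Edidin, W. Graham, *Localization in equivariant intersection theory and the Bott residue formula*, Amer. J. Math. 120 (1998).

[EHKV] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001).

[Ei] M. Eikelberg, *The Picard group of a compact toric variety*, Results Math. 22 (1992).

[Fe] D. Ferrand, *Conducteur, descente et pincement*, Bull. Soc. Math. France 131 (2003).

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

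[FS] W. Fulton, B. Sturmfels, *Intersection theory on toric varieties*, Topology 36 (1997).

[Gr] P. Gross, *The resolution property of algebraic surfaces*, Compos. Math. 148 (2012).

[Hax] P. Haxell, *A note on vertex list colouring*, Combin. Probab. Comput. 10 (2001).

[KM] K. Kaveh, C. Manon, *Toric principal bundles, piecewise linear maps and Tits buildings*, Math. Z. 302 (2022).

[Kl] A. Klyachko, *Equivariant bundles on toral varieties*, Math. USSR-Izv. 35 (1990).

[Ma] S. Mathur, *Experiments on the Brauer map in high codimension*, arXiv:2002.12205.

[MS] S. Mathur, S. Schröer, *The resolution property holds away from codimension three*, arXiv:2109.09623.

[Pa] S. Payne, *Toric vector bundles, branched covers of fans, and the resolution property*, J. Algebraic Geom. 18 (2009).

[PS] M. Perling, S. Schröer, *Vector bundles on proper toric 3-folds and certain other schemes*, Trans. Amer. Math. Soc. 369 (2017).

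[Sc] S. Schröer, *There are enough Azumaya algebras on surfaces*, Math. Ann. 321 (2001).

[SV] S. Schröer, G. Vezzosi, *Existence of vector bundles and global resolutions for singular surfaces*, Compos. Math. 140 (2004).

[St] The Stacks Project.

[To] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004).

[Wa] J. Wahl, *Second Chern class and Riemann–Roch for vector bundles on resolutions of surface singularities*, Math. Ann. 295 (1993).
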